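\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=32mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Rm{\mathrm{Rm}}
\def\cR{\mathcal R}

\title{Local symmetry in harmonic manifolds\\ of nonnegative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study harmonic Riemannian manifolds without assuming completeness. We show that every harmonic manifold is locally isometric to a complete one. As a consequence, the Lichnerowicz conjecture holds in its original local form, in every dimension, whenever the scalar curvature is nonnegative: the manifold is flat or locally a compact symmetric space of rank one. The sign condition is sharp. For \textit{complete} manifolds this was known from the work of Szab\'o, which relies on global spectral theory. Our result applies to an \textit{arbitrarily small} piece of manifold. The proof starts from the fact that the curvature tensor solves an elliptic system while being confined to a sphere. This produces an infinite sequence of extra equations, which rule out every obstacle to analytic continuation along geodesics.
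\end{abstract}

\section{Introduction}

A Riemannian manifold is called harmonic if, in normal coordinates around each point, the volume density is radial near the origin. Equivalently, harmonic functions have the mean value property on small spheres. Flat spaces and symmetric spaces of rank one are harmonic. The Lichnerowicz conjecture, which goes back to \cite{lich}, states that every harmonic manifold is locally isometric to one of them. Both its hypothesis and its conclusion are local.

Local curvature computations prove the conjecture up to dimension four \cite{lich,walker} and in dimension five \cite{nik}. In general dimension, the main classification results rest on global assumptions. Szab\'o \cite{szabo} proved the conjecture for compact manifolds with finite fundamental group, hence for complete manifolds of positive scalar curvature. It also holds for compact manifolds of negative curvature \cite{bcg}, or without focal points \cite{knieper}. On the other hand, Damek and Ricci \cite{dr} found homogeneous counterexamples, all of negative scalar curvature, and Heber \cite{heber} showed that there are no other simply connected homogeneous ones.

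This leaves the local problem open even for positive scalar curvature. Szab\'o uses the eigenspaces of the Laplacian on a compact manifold, and his theorem does not apply to a metric given only on a small ball. Could there be positively curved relatives of the Damek--Ricci spaces which exist only locally? Such a metric might run into a singularity when continued, or it might fail to close up into a manifold. The second failure does occur among locally homogeneous Einstein metrics (see Remark~\ref{remex}).

We approach the question through an idea of Lamy \cite{lamy} from the theory of liquid crystals. He considers a tensor field which solves a semilinear elliptic system and is constrained to a submanifold of the target, that of uniaxial tensors. The component of the system normal to the constraint is an \textit{extra equation}, of first order and quadratic in the gradient. In a ball, he uses it to determine derivatives on the boundary, extends the solution across the boundary, and concludes by analyticity.

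The curvature tensor of a harmonic manifold is in the same situation, the constraint being a sphere. In this case the extra equation is again a spherical constraint, so the procedure can be repeated indefinitely. We deduce in Theorem~\ref{thmein} that an Einstein metric whose curvature tensor has constant length can be continued along every geodesic for all time.

For harmonic metrics we show in Theorem~\ref{thmext} that these continuations fit together: \textit{every harmonic manifold is locally isometric to a complete one}. The local and global classification problems are therefore the same. In Theorem~\ref{thmlich} we conclude that \textit{the local Lichnerowicz conjecture is true whenever the scalar curvature is nonnegative}, and that Heber's classification holds locally. As far as we know, these statements were open in general dimension. The closest extension theorems we know of concern complex submanifolds \cite{calabi,hulin}, where an ambient space is available.

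The paper is organized as follows. Section~\ref{sset} describes the setting. In Section~\ref{sextra} we derive the extra equations and show that they leave only finitely many degrees of freedom. Section~\ref{sein} deals with Einstein metrics and Section~\ref{sharm} with harmonic ones.

\section{Description of the setting}\label{sset}

\subsection{Volume density and harmonicity}

Riemannian manifolds are connected, without boundary, of dimension $n\geq2$, and not necessarily complete. Given a unit vector $v$, we denote by $\gamma_v$ the geodesic with initial velocity $v$, and by $R_v=\Rm(\cdot,v)v$ the Jacobi operator on $v^\perp$. In a parallel orthonormal frame along $\gamma_v$, define $J_v$ and $\theta_v$ by
\begin{equation*}
J_v''+R_{\gamma_v'}J_v=0,\qquad J_v(0)=0,\quad J_v'(0)=\mathbf I,\qquad \theta_v=\det J_v.
\end{equation*}
The manifold $M$ is \emph{harmonic} if, for each $p\in M$ and all small $r$, the number $\theta_v(r)$ is the same for all unit vectors $v\in T_pM$.

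It is classical that a harmonic manifold is Einstein, and that the germ $\theta=\theta_v$ does not depend on $p$ either \cite[Chapter~6]{besse}. Einstein metrics are real analytic in suitable coordinates \cite{dk}, so from now on all metrics are analytic. Harmonicity then means that every Taylor coefficient of $\theta_v$ at $r=0$ is constant on the unit tangent bundle.

If $\mathrm{Ric}=\kappa g$ with $\kappa$ constant, then
\begin{equation*}
\log\frac{\theta_v(r)}{r^{n-1}}=-\frac{\kappa}{6}r^2-\frac{\mathrm{tr}(R_v^2)}{180}r^4+O(r^5).
\end{equation*}
The average of $\mathrm{tr}(R_v^2)$ over the unit sphere is $(|\mathrm{Ric}|^2+\frac32|\Rm|^2)/(n(n+2))$. Hence a harmonic manifold satisfies the well-known conditions
\begin{equation}\label{constraint}
\mathrm{Ric}=\kappa g,\qquad \kappa\ \text{ and }\ |\Rm|\ \text{ constant}.
\end{equation}

\subsection{The curvature algebra}

Let $P$ be a connected component of the orthonormal frame bundle of $M$, and $E_1,\dots,E_n$ its standard horizontal vector fields. The components of a tensor are functions on $P$, on which the $E_a$ act as covariant derivatives. Let $u_1,\dots,u_m$ be the components of $\Rm$. The components of $T_k=\nabla^k\Rm$ are then the functions $E_{a_1}\cdots E_{a_k}u_i$.

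We denote by $\cR_k$ the $\R$-algebra generated by the components of $T_0,\dots,T_k$, and set $\cR_{-1}=\R$. The \emph{curvature algebra} is $\cR=\bigcup_k\cR_k$. It consists of analytic functions on a connected manifold, so it is an integral domain. We write $K_k$ for the fraction field of $\cR_k$. By definition and by the Ricci identity,
\begin{equation}\label{filt}
E_a\cR_k\subset\cR_{k+1},\qquad [E_a,E_b]\,\cR_k\subset\cR_k .
\end{equation}

Two analytic Riemannian manifolds will be called \emph{related} if they are joined by a finite chain of analytic Riemannian manifolds, in which any two consecutive members contain isometric nonempty open subsets.

\begin{rem}\label{remrel}
An analytic identity which holds on an open set holds everywhere. Thus \eqref{constraint} passes from $M$ to every related manifold, and so does harmonicity, with the same germ $\theta$. For the same reason, related manifolds have isomorphic curvature algebras (for a suitable choice of $P$), by an isomorphism which respects the $u_i$ and the $E_a$.
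\end{rem}

\section{The extra equations}\label{sextra}

On an Einstein manifold, the second Bianchi identity and the Ricci identity give
\begin{equation}\label{system}
\Delta T_k=\sum_{i+j=k}T_i*T_j\qquad(k\geq0),
\end{equation}
where $\Delta$ is the rough Laplacian and $*$ stands for a linear combination of contractions (see \cite[Sections~7 and 13]{hamilton}). For $k=0$ this is a semilinear elliptic system for $\Rm$, and \eqref{constraint} confines its solution to a sphere.

\begin{prop}\label{propextra}
Assume \eqref{constraint}. For every $k\geq0$ there is a real polynomial $\Phi_k$ such that
\begin{equation}\label{extra}
|T_k|^2=\Phi_k(T_0,\dots,T_{k-1})\qquad\text{on }P.
\end{equation}
\end{prop}

\begin{proof}
We have to show that $|T_k|^2\in\cR_{k-1}$. For $k=0$ this is \eqref{constraint}.

On components of tensors, $\Delta$ acts as $\sum_aE_a^2$. By \eqref{system} it maps the generators of $\cR_j$ into $\cR_j$. Since
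\begin{equation*}
\Delta(fh)=f\Delta h+h\Delta f+2\sum_aE_af\,E_ah,
\end{equation*}
it follows that $\Delta\cR_j\subset\cR_{j+1}$ for all $j\geq-1$. If $|T_k|^2\in\cR_{k-1}$, we obtain
\begin{equation*}
|T_{k+1}|^2=\tfrac12\Delta|T_k|^2-\langle T_k,\Delta T_k\rangle\in\cR_k,
\end{equation*}
and we conclude by induction.
\end{proof}

\begin{rem}
For $k=1$, equation \eqref{extra} is the component of the system for $\Rm$ normal to the sphere. It is the counterpart of the extra equation of \cite{lamy}, and is a classical formula of Lichnerowicz. For minimal hypersurfaces of constant scalar curvature, the analogues of the cases $k=1,2$ are the basis of \cite{pt}. What matters here is to use all values of $k$ together.
\end{rem}

Differentiating a system of equations produces relations which are \emph{affine} in the highest derivatives. By \eqref{extra} these derivatives also lie on a \emph{sphere}, and a real sphere contains no line. This is the reason for the next result. The ordering argument in its proof is a standard one in differential algebra \cite{kolchin}.

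\begin{prop}\label{propfinite}
Assume \eqref{constraint}. Then $K_{k+1}=K_k$ for some $k\geq0$.
\end{prop}

\begin{proof}
For $\alpha\in\mathbb N^n$ set $u_{\alpha,i}=E_1^{\alpha_1}\cdots E_n^{\alpha_n}u_i$, and call $|\alpha|$ the order of the pair $(\alpha,i)$. By \eqref{filt}, permuting the derivatives in a component of $T_{k+1}$ changes it by an element of $\cR_k$. Hence $\cR_k$ is generated by the $u_{\alpha,i}$ of order at most $k$, and
\begin{equation}\label{shift}
E_au_{\alpha,i}-u_{\alpha+e_a,i}\in\cR_{|\alpha|}.
\end{equation}
We rank the pairs $(\alpha,i)$ by the lexicographic order of $(|\alpha|,i,\alpha_1,\dots,\alpha_n)$. This ranking is preserved by $\alpha\mapsto\alpha+e_a$. We call $(\alpha,i)$ \emph{dependent} if $u_{\alpha,i}$ is algebraic over the field generated over $\R$ by the earlier $u_{\beta,l}$, and \emph{free} otherwise.

Let $(\alpha,i)$ be dependent, of order $k$. Write $u=u_{\alpha,i}$, and let $\Pi(y)=\sum_jc_jy^j$ be its minimal polynomial over that field. Then $\Pi'(u)\neq0$, and
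\begin{equation*}
\Pi'(u)\,E_au=-\sum_j(E_ac_j)\,u^j .
\end{equation*}
Each $c_j$ is a rational expression in the earlier $u_{\beta,l}$. So $E_ac_j$ is a $K_k$-linear combination of the corresponding $E_au_{\beta,l}$. Using \eqref{shift} we find
\begin{equation}\label{affine}
u_{\alpha+e_a,i}\in K_k+\sum K_k\,u_{\beta,l},
\end{equation}
where the sum runs over the pairs of order $k+1$ which precede $(\alpha+e_a,i)$. In particular $(\alpha+e_a,i)$ is dependent.

By Dickson's lemma, a subset of $\mathbb N^n$ has finitely many minimal elements for the componentwise order. We may therefore fix $k$ so large that every dependent pair of order $k+1$ has the form $(\alpha+e_a,i)$ with $(\alpha,i)$ dependent.

Let $t_1,\dots,t_s$ be the functions attached to the free pairs of order $k+1$. They are algebraically independent over $K_k$. By \eqref{affine} and induction along the ranking, the components of $T_{k+1}$ can be written
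\begin{equation*}
(T_{k+1})_I=b_I+\sum_{j=1}^sb_{Ij}\,t_j,\qquad b_I,b_{Ij}\in K_k .
\end{equation*}
Suppose that $s\geq1$. Since $|T_{k+1}|^2\in K_k$ by \eqref{extra}, the coefficient $\sum_Ib_{I1}^2$ of $t_1^2$ vanishes. The $b_{I1}$ are quotients of real valued analytic functions, so they all vanish. This is impossible, because $t_1$ is itself a component of $T_{k+1}$. Hence $s=0$ and $K_{k+1}=K_k$.
\end{proof}

\section{In Einstein manifolds with curvature of constant length}\label{sein}

The extra equations show that each covariant derivative of the curvature is bounded. To continue the metric we need more, namely bounds of analytic type.

\begin{thm}\label{thmein}
Let $M$ satisfy \eqref{constraint}.
\begin{itemize}
\item[(i)] There is a constant $C$ such that, on every manifold related to $M$,
\begin{equation}\label{analytic}
|\nabla^j\Rm|\leq C^{j+1}j!\qquad\forall j\geq0.
\end{equation}
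\item[(ii)] Let $N$ be related to $M$, let $v\in T_pN$ be a unit vector and $\ell>0$. There exist a manifold $N'$ related to $M$, a geodesic $\gamma\colon[-\ell,\ell]\to N'$, and an isometry from a neighborhood of $p$ onto a neighborhood of $\gamma(0)$ which maps $v$ to $\gamma'(0)$.
\end{itemize}
\end{thm}

\begin{rem}\label{remex}
It does not follow that $M$ is locally isometric to a complete manifold. The following example combines the Einstein metrics of \cite{wz} with an observation of Kowalski \cite{kowalski}. Take $f_1,f_2>0$ with $f_1^2+f_2^2=2$, and $a_i=2/(2+f_i^2)$. Let $g_i$ and $\omega_i$ be the metrics and area forms of two unit spheres. On a small ball in $\mathbb S^2\times\mathbb S^2\times\R$ set
\begin{equation*}
g=a_1g_1+a_2g_2+(dt+A)^2,\qquad dA=f_1a_1\omega_1+f_2a_2\omega_2 .
\end{equation*}
Then $\mathrm{Ric}=g$, and $\mathfrak{su}(2)\oplus\mathfrak{su}(2)$ acts transitively by Killing fields. The isotropy algebra is a line of slope $\pm f_1a_1/(f_2a_2)$ in a Cartan subalgebra. On a complete simply connected model these fields would generate an action of $SU(2)\times SU(2)$, whose stabilizers are closed. This is impossible if the slope is irrational.
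\end{rem}

\begin{proof}[Proof of Theorem~\ref{thmein}]
We begin with \textit{(i)}. By Proposition~\ref{propfinite} there exist $k$ and a nonzero $w\in\cR_k$ such that
\begin{equation*}
\cR_{k+1}\subset\mathcal A:=\cR_k[1/w].
\end{equation*}
The finitely generated domain $\mathcal A$ is stable under the $E_a$, and therefore contains $\cR$. After replacing $w$ by a nonzero multiple, we may assume that the real affine variety $V=\mathrm{Spec}\,\mathcal A$ is smooth. The elements of $\cR$ are regular functions on $V$, and the derivations $E_a$ are holomorphic vector fields on the complex manifold $V(\C)$.

The identities \eqref{extra} hold in $\mathcal A$. They therefore hold at every point of $V(\R)$, including the points which do not come from $P$. By induction on the order, \emph{every element of $\cR$ is bounded on $V(\R)$}. We now use the following fact.

\begin{lem}\label{lemmax}
Let $V$ be a smooth irreducible affine variety over $\R$. There is a compact set $\Gamma\subset V(\C)$ such that every regular function $f$ which is bounded on $V(\R)$ satisfies
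\begin{equation*}
|f(x)|\leq\max_\Gamma|f|\qquad\forall x\in V(\R).
\end{equation*}
\end{lem}

The point of Lemma~\ref{lemmax} is that $\Gamma$ does not depend on $f$. We postpone its proof and finish that of the theorem.

Cover $\Gamma$ by finitely many coordinate polydiscs, such that the $u_i$ and the coefficients of the $E_a$ are holomorphic and bounded on the polydiscs of twice the radius. Apply Cauchy's inequality $j$ times, reducing the radius at each step by $1/j$ of the available margin. This gives
\begin{equation*}
\max_\Gamma|E_{a_1}\cdots E_{a_j}u_i|\leq C_1^{j+1}j^j\leq C_2^{j+1}j!\,.
\end{equation*}
By Lemma~\ref{lemmax} the same bound holds on $V(\R)$. Evaluation at a point of $P$ where $w\neq0$ defines a point of $V(\R)$, and such points are dense in $P$. Since $T_j$ has $n^{j+4}$ components, we obtain \eqref{analytic} on $M$. The constant depends only on the curvature algebra, together with the $u_i$ and $E_a$. By Remark~\ref{remrel} it is valid on all related manifolds, which proves \textit{(i)}.

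We turn to \textit{(ii)}, and first establish the following

\vspace{.3em}
\textit{Claim:} there is $\varepsilon>0$ such that, at any point $q$ of any manifold related to $M$, the metric in normal coordinates extends to an analytic Riemannian metric on the ball $B_\varepsilon\subset\R^n$.
\vspace{.3em}

By \eqref{analytic}, the matrix valued series
\begin{equation*}
\mathsf R(x)=\sum_{j\geq0}\frac1{j!}\,(\nabla^j_{x,\dots,x}\Rm)_q(\cdot,x)x
\end{equation*}
converges for $x\in\C^n$ with $|x|<\varepsilon_0$, and satisfies $|\mathsf R(x)|\leq C_3|x|^2$ there. Here and below the constants depend only on $n$ and $C$. Let $X(t,x)$ solve
\begin{equation*}
\partial_t^2X+t^{-2}\mathsf R(tx)X=0,\qquad X(0,x)=0,\quad\partial_tX(0,x)=\mathbf I .
\end{equation*}
The coefficient $t^{-2}\mathsf R(tx)$ is regular at $t=0$. So $X(1,x)$ is holomorphic in $x$, and $|X(1,x)-\mathbf I|\leq C_4|x|^2$. For small real $x$ this is the Jacobi equation along $t\mapsto\exp_q(tx)$, so the metric in normal coordinates is ${}^t\!X(1,x)X(1,x)$. This matrix is positive definite on a real ball of fixed radius, and the \textit{Claim} follows. By analyticity the diameters of $B_\varepsilon$ remain unit speed geodesics.

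Now write the metric of $N$ in Fermi coordinates along $\gamma_v$. It is an analytic germ at the origin of $\R\times\R^{n-1}$. Assume that it extends to an analytic Riemannian metric on a convex neighborhood $N'$ of $[-t_0,t_0]\times\{0\}$, as it does for $t_0=0$. Then $N'$ is related to $M$. The coordinates remain Fermi coordinates along the axis, since this property is expressed by analytic identities.

Apply the \textit{Claim} at the points $(\pm t_0,0)$. In each of the two balls, Fermi coordinates along the diameter tangent to the axis continue those of $N'$. Hence the germ extends to a neighborhood of $[-t_0-\varepsilon/2,t_0+\varepsilon/2]\times\{0\}$. Finitely many steps prove \textit{(ii)}.
\end{proof}

The use of a resolved compactification to describe bounded polynomials is familiar in real algebraic geometry, see for instance \cite{ps}. We combine it with the maximum modulus principle.

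\begin{proof}[Proof of Lemma~\ref{lemmax}]
Let $d=\dim V$. The case $d=0$ is trivial. By Hironaka's theorem \cite{hironaka}, applied over $\R$, the variety $V$ is a dense open subset of a smooth projective real variety $\overline V$, in which $D=\overline V\setminus V$ is a divisor with strict normal crossings. Thus at each $y\in\overline V(\R)$ there are local parameters $z_1,\dots,z_d$, \emph{defined over $\R$}, such that $D=\{z_1\cdots z_r=0\}$ in an affine neighborhood of $y$, with $0\leq r\leq d$. They identify a smaller neighborhood of $y$ in $\overline V(\C)$ with a polydisc $\{|z_j|<2\rho\}$, and real points correspond to real points.

Let $f$ be regular on $V$ and bounded on $V(\R)$. In the polydisc write
\begin{equation*}
f=\frac{\varphi}{z_1^{m_1}\cdots z_r^{m_r}},
\end{equation*}
with $\varphi$ holomorphic and the $m_j\geq0$ minimal. If $m_j>0$, then $\varphi$ does not vanish identically on $\{z_j=0\}$. So it is nonzero at some \emph{real} point of this hyperplane. Near that point $f$ is unbounded on $V(\R)$, a contradiction.

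Hence $f$ is holomorphic in the whole polydisc. On $\{|z_j|\leq\rho\}$, its modulus is bounded by its maximum on the torus $\{|z_1|=\dots=|z_d|=\rho\}$. This torus avoids $D$ and does not depend on $f$. Finitely many of the polydiscs $\{|z_j|<\rho\}$ cover the compact set $\overline V(\R)$, and we let $\Gamma$ be the union of their tori.
\end{proof}

\section{In harmonic manifolds}\label{sharm}

For harmonic metrics the phenomenon of Remark~\ref{remex} cannot occur.

\begin{thm}\label{thmext}
Every harmonic manifold $M$ is locally isometric to a complete, simply connected harmonic manifold $\widehat M$, which is unique up to isometry.
\end{thm}

We will combine this with two classification theorems.
\begin{itemize}
\item \emph{Szab\'o} \cite{szabo}: a compact simply connected harmonic manifold is a compact symmetric space of rank one.
\item \emph{Heber} \cite{heber}: a simply connected homogeneous harmonic manifold is flat, or symmetric of rank one, or a Damek--Ricci space.
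\end{itemize}
Here and below, model spaces are understood up to scaling.

\begin{thm}\label{thmlich}
Let $M$ be a harmonic manifold, not necessarily complete.
\begin{itemize}
\item[(i)] If its scalar curvature is positive, then $M$ is locally isometric to a round sphere, a complex or quaternionic projective space, or the Cayley plane.
\item[(ii)] If its scalar curvature is zero, then $M$ is flat.
\item[(iii)] If its scalar curvature is negative and $M$ is locally homogeneous, then $M$ is locally isometric to a noncompact symmetric space of rank one or to a Damek--Ricci space.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thmext}]
By Theorem~\ref{thmein}\textit{(ii)} and Remark~\ref{remrel}, the germ $\theta$ extends to an analytic function on $\R$. It coincides with $\theta_v$ along every unit speed geodesic of every manifold related to $M$.

Fix $p\in M$. Given $x\in T_pM$, Theorem~\ref{thmein}\textit{(ii)} provides a related manifold $N$ which contains a neighborhood of $p$ and in which $\exp_p(x)$ is defined. We pull back the metric of $N$ to the domain of $\exp_p$, which is an open star-shaped subset of $T_pM$. Two such pull-backs agree near the origin, hence on the intersection of their domains. They define an analytic, positive semidefinite symmetric tensor $G$ on all of $T_pM$. For $|v|=1$ and $r>0$,
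\begin{equation}\label{kernel}
\ker G_{rv}=\ker J_v(r)\subset v^\perp .
\end{equation}
In particular $G_{rv}$ is positive definite if and only if $\theta(r)\neq0$.

Assume first that $\theta$ has no positive zero. Then $\widehat M=(T_pM,G)$ is an analytic Riemannian manifold. The lines through the origin are geodesics defined for all time, so $\widehat M$ is complete by the Hopf--Rinow theorem.

In the remaining case, $\widehat M$ is provided by the following lemma.

\begin{lem}\label{lemclose}
Assume that $\theta$ has a first positive zero $L$. Then the ball $\{|x|<L\}\subset T_pM$, with the metric $G$, is isometric to an open subset of a compact, simply connected, analytic Riemannian manifold $\widehat M$.
\end{lem}

We prove Lemma~\ref{lemclose} below. In both cases $\widehat M$ is complete, simply connected and analytic, and contains an isometric copy of a neighborhood of $p$. So it is harmonic, by Remark~\ref{remrel}.

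A local isometry from a connected open subset of a simply connected analytic manifold into a complete analytic manifold extends to the whole source \cite[Chapter~VI, \S6]{kn}. Applied to the universal cover of $M$, this shows that $M$ is locally isometric to $\widehat M$ around each of its points. Applied to two candidates for $\widehat M$, it gives uniqueness.
\end{proof}

For complete manifolds, the description of the conjugate locus that we are about to use goes back to Allamigeon \cite{alla} and Warner \cite{warner}; see also \cite[Chapter~5]{besse}. Here it has to be obtained from thin neighborhoods of geodesics, and then used to construct the manifold.

\begin{proof}[Proof of Lemma~\ref{lemclose}]
Let $k\geq1$ be the order of the zero $L$, and $S$ the unit sphere of $T_pM$. We show that the kernel of $G$ fibers the sphere of radius $L$ by great spheres (Steps 1--3). We then collapse these fibers (Step 4), and check that no singularity appears (Step 5).

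\vspace{.3em}
\textit{Step 1: along any unit speed geodesic $\gamma\colon[0,L]\to N$, with $N$ related to $M$, the Jacobi fields vanishing at both ends form a space of dimension $k$. They satisfy}
\begin{equation}\label{iso}
|Y'(0)|=|Y'(L)| .
\end{equation}

Let $J=J_{\gamma'(0)}$. The matrix ${}^t\!JJ'$ is symmetric, and a nonzero Jacobi field cannot vanish together with its derivative. So $J'(L)$ maps $\ker J(L)$ isomorphically onto the orthogonal complement of the image of $J(L)$. Hence $\theta=\det J$ vanishes at $L$ to the order $\dim\ker J(L)$, which gives the first assertion.

This assertion also applies to $\gamma$ on $[t,t+L]$, for small $t$. The Jacobi fields vanishing at $t$ and $t+L$ thus form the kernel of a smooth family of linear maps of constant rank. Consequently any $Y$ vanishing at $0$ and $L$ belongs to a smooth family of Jacobi fields $Y_t$, with $Y_0=Y$ and
\begin{equation*}
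Y_t(t)=Y_t(t+L)=0 .
\end{equation*}
The Jacobi field $Z=\partial_tY_t|_{t=0}$ satisfies $Z(0)=-Y'(0)$ and $Z(L)=-Y'(L)$. The Wronskian $\langle Y',Z\rangle-\langle Y,Z'\rangle$ is constant, and its values at $0$ and $L$ give \eqref{iso}.

By \textit{Step 1} and \eqref{kernel}, the formula
\begin{equation*}
\pi(v)=\R v\oplus\ker G_{Lv}
\end{equation*}
defines an analytic map from $S$ to the Grassmannian of $(k+1)$-planes in $T_pM$. The same construction applies at any point $q$ of any related manifold, and we denote the resulting map by $\pi_q$.

\vspace{.3em}
\textit{Step 2: local description of the conjugate locus.}

Let $v\in S$, and choose a related manifold $N$ which contains $\gamma_v([0,L])$. For $v'\in S$ close to $v$ set
\begin{equation*}
e(v')=\gamma_{v'}(L),\qquad\Psi(v')=\gamma_{v'}'(L).
\end{equation*}
Let $\xi\in T_{v'}S$, and let $Y$ be the Jacobi field along $\gamma_{v'}$ with $Y(0)=0$ and $Y'(0)=\xi$. Then $de(\xi)=Y(L)$, and $d\Psi(\xi)$ has horizontal and vertical parts $Y(L)$ and $Y'(L)$.

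By \textit{Step 1}, $e$ has constant rank $n-1-k$. So it maps a small neighborhood $W$ of $v$ submersively onto an analytic submanifold $\Sigma\subset N$ of codimension $k+1$. By Gauss' lemma, $\Psi$ takes its values in the unit normal bundle of $\Sigma$, which has dimension $n-1$. Since $\Psi$ is an immersion, we may assume that it is a diffeomorphism of $W$ onto an open subset of that bundle. By \eqref{iso}, $\Psi$ maps each fiber of $e$ \emph{locally isometrically} into the corresponding unit normal sphere.

\vspace{.3em}
\textit{Step 3: for every $v\in S$, the map $\pi$ is constant on the unit sphere of $\pi(v)$.}

In the situation of \textit{Step 2}, let $q=e(v)$, and let $\nu$ be the normal space of $\Sigma$ at $q$. Every unit vector of $\nu$ close to $\Psi(v)$ is the final velocity of a geodesic of length $L$ from $p$ to $q$. We reverse these geodesics and obtain
\begin{equation*}
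\exp_q(L\eta)=p\qquad\text{for all unit vectors }\eta\in\nu\text{ close to }-\Psi(v).
\end{equation*}
Thus $\nu\subset\pi_q(\eta)$ for such $\eta$, and equality holds because the dimensions agree. The unit sphere of $\nu$ is connected and $\pi_q$ is analytic, so $\pi_q=\nu$ on this whole sphere.

This is the desired property, at the vector $-\Psi(v)$ instead of $v$. But the argument applies to every geodesic of length $L$ in every related manifold. By Theorem~\ref{thmein}\textit{(ii)}, each $v\in S$ is the reversed final velocity of such a geodesic. This proves \textit{Step 3}.

\vspace{.3em}
\textit{Step 4: construction of the manifold $\widehat M$.}

We first check that $\ker d\pi_v=\ker G_{Lv}$. One inclusion is \textit{Step 3}. For the other, let $\mathsf P(v)$ be the orthogonal projection onto $\pi(v)$, and differentiate $\mathsf P(v)v=v$. If $d\pi_v(\xi)=0$, we find $\xi\in\pi(v)\cap v^\perp=\ker G_{Lv}$.

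Hence $\pi$ embeds any sufficiently small analytic disc $D\subset S$ of dimension $n-1-k$ which is transverse to the fibers. Consider the unit sphere bundle of the tautological bundle over $\pi(D)$, and its map $(b,x)\mapsto x$ to $S$. By \textit{Step 3} this map has the left inverse $x\mapsto(\pi(x),x)$. Both manifolds have dimension $n-1$, so the map is an open embedding, with image $\pi^{-1}(\pi(D))$. Since $S$ is compact, it follows that $\pi(D)$ is open in $B:=\pi(S)$.

Thus $B$ is a compact analytic submanifold of the Grassmannian, and $S$ is identified with the unit sphere bundle of the tautological bundle $F\to B$, of rank $k+1$. We define $\widehat M$ by gluing the open ball $\{|x|<L\}\subset T_pM$ to the open disc bundle of radius $L$ in $F$, through
\begin{equation}\label{glue}
(L-s)v\in T_pM\quad\longleftrightarrow\quad sv\in F_{\pi(v)},\qquad v\in S,\ 0<s<L .
\end{equation}
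This is a compact analytic manifold: it is the union of a closed ball and a closed disc bundle, both of radius $L/2$, along their common boundary. The zero section $B$ has codimension $k+1\geq2$ and its complement is a ball. So $\widehat M$ is simply connected. The tensor $G$ is an analytic Riemannian metric on $\widehat M\setminus B$.

\vspace{.3em}
\textit{Step 5: $G$ extends across $B$ as an analytic Riemannian metric.}

Fix $v\in S$ and use the notation of \textit{Step 2}. We take for $W$ a product neighborhood for the submersion $\pi$, so that $U=\pi(W)$ and the fibers $W\cap F_b$ are connected. Since $de$ and $d\pi$ have the same kernel, we have $e=\sigma\circ\pi$ on $W$. If $W$ is small enough, $\sigma\colon U\to\Sigma$ is an analytic diffeomorphism.

By \textit{Step 2}, the restriction of $\Psi$ to $W\cap F_b$ is a local isometry between unit spheres of dimension $k$. It is therefore the restriction of a linear isometry $\Lambda_b$, from $F_b$ onto the normal space of $\Sigma$ at $\sigma(b)$. The map $\Lambda_b$ depends analytically on $b$, as one sees by evaluating it on local analytic frames of $F$ with values in $W$. After shrinking $U$ and $W$, there is $\delta\in(0,L)$ such that
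\begin{equation*}
\tau(x)=\exp_{\sigma(b)}(-\Lambda_bx),\qquad b\in U,\ x\in F_b,\ |x|<\delta,
\end{equation*}
is an analytic diffeomorphism onto an open subset of $N$. Let $g_N$ be the metric of $N$. Then $\tau^*g_N$ is an analytic Riemannian metric on this disc bundle, zero section included.

For $v'\in W$ and $0<s<\delta$ we have
\begin{equation*}
\tau(sv')=\gamma_{v'}(L-s)=\exp_p\big((L-s)v'\big).
\end{equation*}
In view of \eqref{glue}, this shows that $\tau^*g_N=G$ on the open set formed by these points $sv'$. Both tensors are analytic on $\{x\in F|_U:0<|x|<\delta\}$, which is connected because $k\geq1$. So they agree on all of it, and $\tau^*g_N$ is the required extension near $\pi(v)$. The local extensions agree with each other by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmlich}]
Let $\widehat M$ be given by Theorem~\ref{thmext}. It is Einstein, with the same constant $\kappa$ as $M$.

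If $\kappa>0$, then $\widehat M$ is compact by Myers' theorem. Szab\'o's theorem gives \textit{(i)}.

If $\kappa=0$, then $\widehat M$ is not compact, again by Szab\'o's theorem. By Lemma~\ref{lemclose}, $\theta$ has no positive zero. So $\widehat M$ is complete, simply connected and without conjugate points, and all its geodesics are minimizing. By the theorem of Cheeger and Gromoll \cite{cg}, a complete manifold of nonnegative Ricci curvature splits isometrically along any such geodesic. Every tangent vector therefore extends to a parallel vector field, which gives \textit{(ii)}.

If $M$ is locally homogeneous, any two points of some open subset of $\widehat M$ are matched by a local isometry. These local isometries extend to isometries of $\widehat M$ \cite[Chapter~VI, \S6]{kn}. The isometry group thus has an open orbit. Its orbits are closed, so $\widehat M$ is homogeneous, and Heber's theorem gives \textit{(iii)}.
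\end{proof}

\section{Conclusions and perspectives}

\subsection{Conclusions}

A harmonic metric, however small its domain, determines a complete harmonic manifold. Two separate mechanisms are responsible for this. Singularities are excluded by the extra equations, which use only the Einstein condition and the constant length of the curvature tensor. Failure to close up is excluded because the first conjugate point occurs at the same distance, and with the same multiplicity, on all geodesics.

It follows that any local property of complete simply connected harmonic manifolds is shared by all harmonic manifolds. In particular, every counterexample to the Lichnerowicz conjecture, complete or not, has negative scalar curvature and is locally isometric to a complete harmonic metric on $\R^n$.

\subsection{Perspectives}

We have not classified harmonic manifolds of negative scalar curvature. By Theorem~\ref{thmlich}\textit{(iii)}, the remaining question is whether they are locally homogeneous. Proposition~\ref{propfinite} places the derivatives of the curvature of such a manifold on a finite dimensional algebraic variety, and one may hope to study the question there.

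A second problem concerns the larger class \eqref{constraint}. The example of Remark~\ref{remex} fails to have a complete model because an isotropy algebra generates a subgroup which is not closed. It would be interesting to describe all obstructions to a complete model in this class.

\begin{thebibliography}{99}
\small

\bibitem{alla} A.-C. Allamigeon, Propri\'et\'es globales des espaces de Riemann harmoniques, \textit{Ann. Inst. Fourier} 15 (1965), 91--132.

\bibitem{besse} A. L. Besse, \textit{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem{bcg} G. Besson, G. Courtois and S. Gallot, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative, \textit{Geom. Funct. Anal.} 5 (1995), 731--799.

\bibitem{calabi} E. Calabi, Isometric imbedding of complex manifolds, \textit{Ann. of Math.} 58 (1953), 1--23.

\bibitem{cg} J. Cheeger and D. Gromoll, The splitting theorem for manifolds of nonnegative Ricci curvature, \textit{J. Differential Geom.} 6 (1971), 119--128.

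\bibitem{dr} E. Damek and F. Ricci, A class of nonsymmetric harmonic Riemannian spaces, \textit{Bull. Amer. Math. Soc.} 27 (1992), 139--142.

\bibitem{dk} D. DeTurck and J. Kazdan, Some regularity theorems in Riemannian geometry, \textit{Ann. Sci. \'Ecole Norm. Sup.} 14 (1981), 249--260.

\bibitem{hamilton} R. Hamilton, Three-manifolds with positive Ricci curvature, \textit{J. Differential Geom.} 17 (1982), 255--306.

\bibitem{heber} J. Heber, On harmonic and asymptotically harmonic homogeneous spaces, \textit{Geom. Funct. Anal.} 16 (2006), 869--890.

\bibitem{hironaka} H. Hironaka, Resolution of singularities of an algebraic variety over a field of characteristic zero I, II, \textit{Ann. of Math.} 79 (1964), 109--326.

\bibitem{hulin} D. Hulin, Sous-vari\'et\'es complexes d'Einstein de l'espace projectif, \textit{Bull. Soc. Math. France} 124 (1996), 277--298.

\bibitem{knieper} G. Knieper, New results on noncompact harmonic manifolds, \textit{Comment. Math. Helv.} 87 (2012), 669--703.

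\bibitem{kn} S. Kobayashi and K. Nomizu, \textit{Foundations of differential geometry}, Vol.~I, Interscience, 1963.

\bibitem{kolchin} E. R. Kolchin, \textit{Differential algebra and algebraic groups}, Academic Press, 1973.

\bibitem{kowalski} O. Kowalski, Counter-example to the ``second Singer's theorem'', \textit{Ann. Global Anal. Geom.} 8 (1990), 211--214.

\bibitem{lamy} X. Lamy, Uniaxial symmetry in nematic liquid crystals, \textit{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 32 (2015), 1125--1144.

\bibitem{lich} A. Lichnerowicz, Sur les espaces riemanniens compl\`etement harmoniques, \textit{Bull. Soc. Math. France} 72 (1944), 146--168.

\bibitem{nik} Y. Nikolayevsky, Two theorems on harmonic manifolds, \textit{Comment. Math. Helv.} 80 (2005), 29--50.

\bibitem{pt} C.-K. Peng and C.-L. Terng, Minimal hypersurfaces of spheres with constant scalar curvature, in \textit{Seminar on minimal submanifolds}, Princeton Univ. Press, 1983.

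\bibitem{ps} D. Plaumann and C. Scheiderer, The ring of bounded polynomials on a semi-algebraic set, \textit{Trans. Amer. Math. Soc.} 364 (2012), 4663--4682.

\bibitem{szabo} Z. I. Szab\'o, The Lichnerowicz conjecture on harmonic manifolds, \textit{J. Differential Geom.} 31 (1990), 1--28.

\bibitem{walker} A. G. Walker, On Lichnerowicz's conjecture for harmonic 4-spaces, \textit{J. London Math. Soc.} 24 (1949), 21--28.

\bibitem{wz} M. Wang and W. Ziller, Einstein metrics on principal torus bundles, \textit{J. Differential Geom.} 31 (1990), 215--248.

\bibitem{warner} F. W. Warner, Conjugate loci of constant order, \textit{Ann. of Math.} 86 (1967), 192--212.

\end{thebibliography}

\end{document}
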